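\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{corr}{Corollary}[section]
\newtheorem{ex}{Example}[section]
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\e{\varepsilon}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\esssup}{\operatorname*{ess\,sup}}
\newcommand{\mean}[1]{\langle #1\rangle}

\title[The Wiener test in the conformal dimension]{The Wiener test for
higher-order elliptic equations in the conformal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract} We characterize the regular boundary points of
quasilinear elliptic equations of order $2m$ with $p$-growth and real
measurable coefficients in dimension $n=mp$. A point is regular if and
only if the Wiener integral of the $(m,p)$-capacity diverges. This
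extends the theorems of Maz'ya on linear operators with constant
coefficients and of Lindqvist and Martio on equations of second order.
We also estimate the modulus of continuity at the boundary, and we show
that the test fails for complex coefficients. The proofs rely on the
fact that, in this dimension, derivatives of order $m$ obey the
first-order chain rule up to quadratic errors.
\end{abstract}

\maketitle

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction and statement of the main results}\label{intro}

This paper is concerned with the continuity of solutions of elliptic
equations of high order at boundary points of an arbitrary bounded open
set $\Omega\subset\R^n$. The model for results of this type is Wiener's
theorem \cite{Wi}: a point $x_0\in\partial\Omega$ is regular for the
Laplacian if and only if
$$
\int_0^1\capa_{1,2}\big(\bar B(x_0,r)\setminus\Omega\big)\,
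\frac{dr}{r^{n-1}}=\infty .
$$
Here the capacities of a compact set $K$ are defined
by\footnote{Functions are real-valued, except in Theorem \ref{main-C}
and its proof.}
\begin{equation}\label{cap}
\capa_{m,p}(K)=\inf\big\{\|v\|^p_{W^{m,p}(\R^n)}:\
v\in C_c^\infty(\R^n),\ v=1\text{ near }K\big\}.
\end{equation}

For equations of second order, such tests depend only on the growth of
the equation. Littman, Stampacchia and Weinberger \cite{LSW} proved this
for linear equations in divergence form with bounded measurable
coefficients. For equations of $p$-Laplace type, the sufficiency of the
corresponding condition is due to Maz'ya \cite{M70} and, in greater
generality, to Gariepy and Ziemer \cite{GZ}. Its necessity was proved by
Lindqvist and Martio \cite{LM} for $p>n-1$, in particular in the
conformal case $p=n$, and by Kilpel\"ainen and Mal\'y \cite{KM} in
general.

This theory makes essential use of the maximum principle, which is lost
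for equations of order $2m\ge4$. Nevertheless, Maz'ya \cite{M02} proved
the Wiener test in dimension $n=2m$ for homogeneous linear elliptic
operators with \emph{constant} real coefficients. For $n>2m$ he obtained
it under a weighted positivity condition. Mayboroda and Maz'ya
\cite{MM1}, \cite{MM2} treated the derivatives of polyharmonic functions
for $n\le2m+1$. These works are based on weighted integral inequalities
for the operator at hand. To our knowledge, no necessary and sufficient
condition has been available for higher-order equations with measurable
coefficients, or for higher-order equations of $p$-Laplace type.

For such equations the relevant dimension is $n=mp$, in which the energy
$\int|\nabla^mu|^p$ is invariant under dilations. Indeed, for $n<mp$
all boundary points are regular by Sobolev's embedding. For $n>mp$
solutions may be unbounded in the interior, already when $m=p=2$
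\cite{M68}. For $n=mp$ interior continuity has been known since the work
of Frehse \cite{Fr}, Widman \cite{Wd} and Skrypnik (see \cite{Sk}). We
shall solve the boundary problem in this dimension.

Let us describe the setting. We fix integers $1\le m<n$ and put
$$
p=n/m,\qquad p'=p/(p-1).
$$
Let $D=\sum_{|\alpha|=m}c_\alpha\partial^\alpha$, with constants
$c_\alpha\in\R^N$ such that $\sum c_\alpha\xi^\alpha\ne0$ for all
$\xi\in\R^n\setminus\{0\}$. Examples are $\nabla^m$ and, for even $m$,
$\Delta^{m/2}$. Let $A:\R^n\times\R^N\to\R^N$ be measurable in the first
variable, and continuous and monotone in the second. We assume that
\begin{equation}\label{struct}
A(x,\xi)\cdot\xi\ge\lambda|\xi|^p,\qquad
|A(x,\xi)|\le\Lambda|\xi|^{p-1}
\end{equation}
for some $\lambda,\Lambda>0$. A solution of the Dirichlet problem with
data $\psi\in W^{m,p}(\R^n)$ is a function $u$ such that
\begin{equation}\label{DP}
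u-\psi\in W_0^{m,p}(\Omega),\qquad
\int A(x,Du)\cdot D\varphi\,dx=0\quad
\text{for all }\varphi\in W_0^{m,p}(\Omega).
\end{equation}
Solutions exist by the Browder--Minty theorem, and this is the only use
we make of monotonicity. They are continuous in $\Omega$ (this is
reproved in Section \ref{max}). We call $x_0\in\partial\Omega$
\emph{regular} if, for every $\psi\in C_c^\infty(\R^n)$, every solution
satisfies $u(x)\to\psi(x_0)$ as $\Omega\ni x\to x_0$.

Our first result is the Wiener test for \eqref{DP}.

\begin{thm}\label{main-W} A point $x_0\in\partial\Omega$ is regular if
and only if
\begin{equation}\label{wiener}
\int_0^1\capa_{m,p}\big(\bar B(x_0,r)\setminus\Omega\big)^{\frac1{p-1}}
\,\frac{dr}{r}=\infty .
\end{equation}
In particular, regularity depends neither on $A$ nor on $D$.
\end{thm}

The sufficiency of \eqref{wiener} follows from an estimate of the
modulus of continuity.

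\begin{thm}\label{main-E} Let $u$ solve \eqref{DP}, where
$\psi\in W^{m,p}\cap W^{m,q}(\R^n)$ for some $q>p$, and let
$x_0\in\partial\Omega$. Then there is a constant $C_u$ such that
\begin{equation}\label{modulus}
|u(x)-\psi(x)|\le C_u\exp\Big(-c\int_{|x-x_0|}^1
\capa_{m,p}\big(\bar B(x_0,r)\setminus\Omega\big)^{\frac1{p-1}}\,
\frac{dr}r\Big)
\end{equation}
for all $x\in\Omega$ with $|x-x_0|<1$. The constant $c>0$ depends only
on $n$, $D$, $\lambda$ and $\Lambda$.
\end{thm}

Interior continuity in dimension $n=mp$ also holds for elliptic systems
\cite{Wd}. One might therefore expect Theorem \ref{main-W} to extend to
systems. Our third result shows that it does not, even for $m=1$ and
$n=p=2$.

\begin{thm}\label{main-C} There are a bounded domain
$\Omega\subset\R^2$ which satisfies \eqref{wiener} at
$x_0=0\in\partial\Omega$, a measurable function $a$ with values in
$\{1+6i,1-6i\}$, and $\psi\in C_c^\infty(\R^2)$ such that the solution
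of
$$
\operatorname{div}(a\nabla u)=0,\qquad
u-\psi\in W_0^{1,2}(\Omega;\mathbb C),
$$
is unbounded in every neighbourhood of $0$.
\end{thm}

The idea behind Theorems \ref{main-W} and \ref{main-E} is the following.
For $n=mp$, the rules $D\phi(u)=\phi'(u)Du$ and $D(uv)=uDv+vDu$ hold in
$L^p$ up to errors which are at least \emph{quadratic} in a
dilation-invariant seminorm. On the ball of radius $e^{-t}$ this
seminorm of a solution is $O(t^{-1/p'})$, whatever the set $\Omega$.
Hence arguments designed for equations of second order remain valid up
to errors $O(t^{-\tau})$ with a small $\tau>0$. Such errors cannot be
summed over dyadic radii. They can be summed when $t$ itself runs
through a geometric sequence, and these very sparse radii still detect
the divergence of \eqref{wiener}.

Several ingredients are classical. We use De Giorgi's iteration
\cite{DG}, Moser's logarithmic estimate \cite{Mo}, and the way in which
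Gariepy and Ziemer \cite{GZ} bound a capacity in terms of a
supersolution. The proof of necessity uses the principle, familiar from
\cite{LM} and \cite{KM}, that the energy between two levels is
proportional to their distance. Nonlinear test functions for
higher-order equations with $n=mp$ go back to Frehse's proof of
boundedness \cite{Fr}.

Section \ref{calc} sets up the calculus just described. In Section
\ref{max} we prove a substitute for the maximum principle. Theorem
\ref{main-E} is proved in Section \ref{suff}, and the necessity of
\eqref{wiener} in Section \ref{nec}. Section \ref{cases} records some
special cases. Section \ref{further} contains the proof of Theorem
\ref{main-C} and remarks on the scope of the results.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Calculus in the conformal dimension}\label{calc}

From now on $x_0=0$, and elements of $W_0^{m,p}(\Omega)$ are extended by
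zero. Unless stated otherwise, $C$ and $c$ are positive constants which
depend only on $n,D,\lambda,\Lambda$. For a measurable set $E$ we put
$$
[v]_E=\sum_{j=1}^m\|\nabla^jv\|_{L^{n/j}(E)},\qquad [v]=[v]_{\R^n}.
$$
This seminorm is invariant under dilations and vanishes on constants.
The inequalities of Sobolev and of Calder\'on--Zygmund give
\begin{equation}\label{CZ}
[v]\le C\|\nabla^mv\|_p\le C\|Dv\|_p,\qquad v\in W^{m,p}(\R^n).
\end{equation}

\subsection{The chain rule}

\begin{lemm}\label{chain} Let $B$ be a ball, $v\in W^{m,p}(B)$, and let
$E\subset B$ be measurable.
\begin{itemize}
\item[(i)] For $w\in C^\infty(\bar B)$ we have
$\|D(vw)-vDw-wDv\|_{L^p(E)}\le C[v]_E[w]_E$.
\item[(ii)] Let $\phi\in C^\infty(\R)$ with
$K_l=\sup|\phi^{(l)}|<\infty$ for $1\le l\le m$. Then
$\phi(v)\in W^{m,p}(B)$, and
$$
\|D\phi(v)-\phi'(v)Dv\|_{L^p(E)}\le C\sum_{l=2}^mK_l[v]_E^l,\qquad
[\phi(v)]_E\le C\sum_{l=1}^mK_l[v]_E^l .
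$$
\item[(iii)] If, in addition, $\phi(0)=0$ and
$v\in W_0^{m,p}(\Omega)$, then $\phi(v)\in W_0^{m,p}(\Omega)$.
\end{itemize}
\end{lemm}

\begin{proof} Part (i) follows from Leibniz' rule and H\"older's
inequality, since $j/n+(m-j)/n=1/p$. For smooth $v$ we have
\begin{equation}\label{faa}
\nabla^j\phi(v)=\phi'(v)\nabla^jv+\sum_{l=2}^j\phi^{(l)}(v)
\sum_{j_1+\dots+j_l=j}\nabla^{j_1}v*\dots*\nabla^{j_l}v ,
\end{equation}
where all $j_i\ge1$ and $*$ indicates a multilinear expression with
constant coefficients. Suppose that $v_k\to v$ in $W^{m,p}(B)$ and
almost everywhere. Then $\nabla^iv_k\to\nabla^iv$ in $L^{n/i}(B)$ for
$1\le i\le m$. Hence the products in \eqref{faa} converge in
$L^{n/j}(B)$, while the factors $\phi^{(l)}(v_k)$ converge boundedly
almost everywhere. Thus \eqref{faa} holds almost everywhere for all
$v\in W^{m,p}(B)$, and the map $v\mapsto\phi(v)$ is continuous on
$W^{m,p}(B)$. Now (ii) follows from H\"older's inequality, and (iii)
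follows by approximating $v$ from $C_c^\infty(\Omega)$.
\end{proof}

\subsection{Cut-off functions and spherical means}

We use logarithmic radii and write
$$
B_t=\{|x|<e^{-t}\},\qquad S_t=B_t\setminus\bar B_{t+1},\qquad
\mean v_t=\fint_{\partial B_t}v ,
$$
where $v$ on $\partial B_t$ is understood as a trace. For $t\ge1$ we put
$$
\e_t=t^{-1/p'}.
$$
Then $\e_t^p=t^{1-p}$, and $\e_t\le t^{-1/n}$ because $1/p'=(n-m)/n$.

Two kinds of cut-off functions will be needed. Fix
$\zeta\in C_c^\infty(B_0)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_1$,
and let $\zeta_t(x)=\zeta(e^tx)$. Lemma \ref{chain}(i) gives
\begin{equation}\label{zeta}
\|D(\zeta_tv)-\zeta_tDv\|_p\le
C[v]_{S_t}+C\Big(\fint_{S_t}|v|^p\Big)^{1/p}.
\end{equation}
Next, fix a smooth $\chi:\R\to[0,1]$ which equals $0$ on $(-\infty,1]$
and $1$ on $[2,\infty)$. For $t\ge1$ let
$\eta_t(x)=\chi(t^{-1}\log(1/|x|))$. This smooth function vanishes
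outside $B_t$ and equals $1$ on $B_{2t}$. It satisfies
\begin{equation}\label{eta}
|\nabla^j\eta_t|\le Ct^{-1}|x|^{-j}\quad(1\le j\le m),\qquad
[\eta_t]\le C\e_t .
\end{equation}

\begin{lemm}\label{means} Let $v\in W^{m,p}(B_t)$.
\begin{itemize}
\item[(i)] $\big(\fint_{S_t}|v-\mean v_t|^p\big)^{1/p}
+\fint_{\partial B_t}|v-\mean v_t|\le C[v]_{S_t}$.
\item[(ii)] $|\mean v_s-\mean v_t|\le C(s-t)^{1/p'}[v]_{B_t}$ for all
$s\ge t$.
\item[(iii)] If $t\ge2$, then $[v]_{S_s}\le Ct^{-1/n}[v]_{B_t}$ for some
$s\in[t,2t-1]$.
\item[(iv)] If $t\ge2$, then
$[v]_{B_{2t}}\le C\|Dv\|_{L^p(B_t)}+Ct^{-1/n}[v]_{B_t}$.
\end{itemize}
\end{lemm}

\begin{proof} In (i) and (ii) we may take $t=0$. Part (i) consists of
the Poincar\'e and trace inequalities in $W^{1,n}(S_0)$. Since
$(m-1)p=n-p<n$, Hardy's inequality of order $m-1$ yields
$$
\int_0^\infty\Big|\frac d{ds}\mean v_s\Big|^pds
\le C\int_{B_0}\frac{|\nabla v|^p}{|x|^{n-p}}
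\le C\|\nabla v\|^p_{W^{m-1,p}(B_0)}\le C[v]_{B_0}^p .
$$
This gives (ii) by H\"older's inequality.

For (iii), normalize $[v]_{B_t}=1$. Then
$\sum_j|\nabla^jv|^{n/j}$ has integral at most $m$ over $B_t$. So its
integral over one of the shells $S_{t+i}$, $0\le i<\lfloor t\rfloor$, is
at most $2m/t$. On that shell the $j$th term of the seminorm is at most
$(2m/t)^{j/n}$.

For (iv), take $s$ as in (iii), apply \eqref{CZ} to
$\zeta_s(v-\mean v_s)$, and use \eqref{zeta} and (i).
\end{proof}

We abbreviate
$$
\omega(t)=\capa_{m,p}(\bar B_t\setminus\Omega)^{\frac1{p-1}},\qquad
\theta(t)=t\,\omega(t).
$$
The function $\omega$ is non-increasing, and \eqref{wiener} means that
$\int_0^\infty\omega\,dt=\infty$. Inserting $\eta_{t/3}$ in \eqref{cap}
shows that $\theta(t)\le C$ for $t\ge3$.

\subsection{Quasi-solutions}

It is convenient to subtract the boundary data. Put
$\lambda_1=2^{-p}\lambda$ and $\Lambda_1=2^p\Lambda$. Let $q>p$ and
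$0\le g\in L^q(\R^n)$. We call $u\in W_0^{m,p}(\Omega)$ a
\emph{quasi-solution} with defect $g$ if there is a field
$F\in L^{p'}(\R^n;\R^N)$ such that
\begin{equation}\label{weak}
\int F\cdot D\varphi=0\quad\text{for all }\varphi\in W_0^{m,p}(\Omega)
\end{equation}
and
\begin{equation}\label{quasi}
F\cdot Du\ge\lambda_1|Du|^p-g^p,\qquad
|F|\le\Lambda_1|Du|^{p-1}+g^{p-1}.
\end{equation}
If $u$ solves \eqref{DP} with $\psi$ as in Theorem \ref{main-E}, then
Young's inequality shows that $u-\psi$ is a quasi-solution, with
$F=A(x,Du)$ and $g=C|D\psi|$.

If $u$ is a quasi-solution and $b\in\R\setminus\{0\}$, then $bu$ is a
quasi-solution with field $|b|^{p-2}bF$ and defect $|b|g$. Moreover,
$u(y+r\,\cdot)$ is a quasi-solution on the rescaled set. Its defect has
$L^q$-norm $r^\kappa\|g\|_q$, where
$$
\kappa=m-n/q>0 .
$$
H\"older's inequality also gives
$\|g\|_{L^p(B_t)}\le Ce^{-\kappa t}\|g\|_q$.

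%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The substitute for the maximum principle}\label{max}

The next estimate holds on every ball, regardless of how it meets
$\partial\Omega$. It is essential for us that the mean value enters with
coefficient exactly $1$.

\begin{prop}\label{DG} Let $u$ be a quasi-solution and $B$ a ball of
radius $r$. Let $a$ be the mean of $u$ over $\partial(2B)$, and put
$\Sigma=[u]_{2B}+r^\kappa\|g\|_q$. Then
$$
\esssup_B|u|\le|a|+C\Sigma .
$$
If $2B\subset\Omega$, then $\esssup_B|u-a|\le C\Sigma$. Here $C$ may
also depend on $q$.
\end{prop}

In particular, quasi-solutions are bounded, and they are continuous in
$\Omega$.

\begin{proof} We may assume that $B=B(0,1)$ and $\Sigma=1$. Put
$h=\max(a,0)$ for the first assertion and $h=a$ for the second. Since
$u$ can be replaced by $-u$, it suffices to show that $u\le h+2T$ on $B$
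for a large constant $T\ge1$. In this proof, $C$ and $b>1$ are constants
which may depend on $q$, but not on $T$ or on the index $i$.

For $i\ge0$ we define
$$
h_i=h+T(2-2^{-i}),\quad B^i=B(0,1+2^{-i}),\quad
E_i=B^i\cap\{u>h_i\},\quad Y_i=[u]_{E_i}.
$$
Thus $1\ge Y_0\ge Y_1\ge\cdots$. Poincar\'e's inequality gives
$|E_0|\le C/T$, and we take $T$ so large that $|E_0|\le|B|/2$. Then
$(u-h_i)_+$ vanishes on at least half of $B^i$, and its gradient has
norm at most $Y_i$ in $L^n(B^i)$. Hence
\begin{equation}\label{SP}
\|(u-h_i)_+\|_{L^k(B^i)}\le C_kY_i\qquad\text{for all }1\le k<\infty .
\end{equation}
Let $\sigma=\min(1/p-1/q,\,1/(2n))$. For $i\ge1$ we have
$u-h_{i-1}\ge2^{-i}T$ on $E_i$. Chebyshev's inequality and \eqref{SP}
with $k=2/\sigma$ therefore give
\begin{equation}\label{meas}
\|g\|_{L^p(E_i)}\le C|E_i|^\sigma\le C4^iT^{-2}Y_{i-1}^2 .
\end{equation}

Choose a smooth function $\phi_i$ such that $\phi_i=0$ on
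$(-\infty,h_i]$, $0\le\phi_i'\le1$, $\phi_i'=1$ on $[h_{i+1},\infty)$,
and $|\phi_i^{(l)}|\le C(2^i/T)^{l-1}$ for $1\le l\le m$. Choose
$\xi_i\in C_c^\infty(B^i)$ with $0\le\xi_i\le1$, $\xi_i=1$ on $B^{i+1}$
and $|\nabla^j\xi_i|\le C2^{ij}$. Put $v_i=\xi_i\phi_i(u)$. Then
$v_i\in W_0^{m,p}(\Omega)$, because $\phi_i(0)=0$ in the first case and
$B^i\subset\Omega$ in the second. We write
$$
Dv_i=\xi_i\phi_i'(u)Du+R_i .
$$
By \eqref{faa}, both terms vanish almost everywhere outside $E_i$.

The error in the chain rule contributes at most $Cb^iT^{-1}Y_i^2$ to
$\|R_i\|_p$. The remaining terms of $R_i$ have the form
$\nabla^{m-j}\xi_i*\nabla^j\phi_i(u)$ with $0\le j<m$. For $j\ge1$,
Lemma \ref{chain}(ii) and H\"older's inequality bound their $L^p$-norms
by $Cb^i|E_i|^{(m-j)/n}$. For $j=0$, we use
$0\le\phi_i(u)\le(u-h_i)_+$ and \eqref{SP} with $k=2p$ to get the bound
$Cb^i|E_i|^{1/(2p)}$. In view of \eqref{meas}, it follows that
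\begin{equation}\label{Ri}
\|R_i\|_p\le Cb^iT^{-1}Y_{i-1}^2,\qquad i\ge1 .
\end{equation}

By \eqref{quasi} and \eqref{meas}, we have
$\|F\|_{L^{p'}(E_i)}\le Cb^iY_{i-1}^{p-1}$. Testing \eqref{weak} with
$v_i$, we obtain
$$
\lambda_1\int_{E_{i+1}}|Du|^p\le\int_{E_i}g^p+
\|F\|_{L^{p'}(E_i)}\|R_i\|_p\le Cb^iT^{-1}Y_{i-1}^{p+1}.
$$
The derivatives of $v_{i+1}$ and of $u$ of orders $1,\dots,m$ agree
almost everywhere on $E_{i+2}$. So \eqref{CZ} and \eqref{Ri} imply
$$
Y_{i+2}\le C\|Dv_{i+1}\|_p\le C\|Du\|_{L^p(E_{i+1})}+C\|R_{i+1}\|_p
\le Cb^iT^{-1/p}Y_{i-1}^{1+1/p}.
$$
If $T$ is large enough, induction on $k$ now gives
$Y_{3k}\le b^{-3pk}$. By \eqref{SP}, we conclude that $(u-h-2T)_+=0$
almost everywhere on $B$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The boundary estimate}\label{suff}

In this section we prove the following form of Theorem \ref{main-E}.
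The symbol $C_u$ stands for constants which may depend on $\Omega$, $u$,
$g$ and $q$, but never on $t$.

\begin{thm}\label{decay} Let $u$ be a quasi-solution, and put
$M(t)=\esssup_{B_t}|u|$. Then
$$
M(t)\le C_u\exp\Big(-c\int_0^t\omega(s)\,ds\Big),\qquad t\ge0 .
$$
\end{thm}

\subsection{The decay of the energy}

We begin with an estimate which does not involve the geometry of
$\Omega$.

\begin{lemm}\label{energy} We have $[u]_{B_t}\le C_u\e_t$ for $t\ge1$.
\end{lemm}

\begin{proof} Put $Y(t)=[u]_{B_t}$. Since $u$ is bounded, Lemma
\ref{chain}(i) and \eqref{eta} give
$\|D(\eta_tu)-\eta_tDu\|_p\le C_u\e_t$. Also
$\|g\|_{L^p(B_t)}\le C_u\e_t$. Testing \eqref{weak} with $\eta_tu$, we
find
$$
\|Du\|^p_{L^p(B_{2t})}\le C_u\e_t^p+C_u\e_tY(t)^{p-1}.
$$
Lemma \ref{means}(iv) and Young's inequality then show that
$Y(4t)\le\frac18Y(t)+C_u\e_t$ for large $t$. Hence $Z(t)=Y(t)/\e_t$
satisfies $Z(4t)\le\frac12Z(t)+C_u$ for large $t$. As $Z$ is locally
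bounded, it is bounded.
\end{proof}

\subsection{The decay of the supremum}

\begin{prop}\label{step} There is a number $\tau=\tau(m,n)>0$ such that
\begin{equation}\label{one-step}
M(32t)\le\big(1-c\,\theta(32t)\big)M(t)+C_ut^{-\tau}
\end{equation}
for all sufficiently large $t$.
\end{prop}

\begin{proof} We may assume that $|u|\le1/2$. Put
$$
\e=\e_t,\qquad \delta=t^{-\tau}\le\tfrac12,\qquad
H=M(t)+\delta\in[\delta,1].
$$
Let $U=\pm u/H$, with the sign chosen so that $\mean U_{4t}\ge0$, and
let $v=1-U$. Then
$$
|U|\le1-\delta\quad\text{and}\quad\delta\le v\le2\qquad\text{on }B_t .
$$
The function $U$ is a quasi-solution. We denote its field and its defect
by $F_U$ and $g_U$. By Lemma \ref{energy},
\begin{gather*}
[U]_{B_t}\le C_u\e/\delta,\qquad
\|F_U\|_{L^{p'}(B_t)}\le C_u(\e/\delta)^{p-1},\\
\|g_U\|_{L^p(B_t)}\le C_ue^{-\kappa t}/\delta .
\end{gather*}

Below, $\rho$ denotes any quantity which is bounded by
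$C_u\delta^{-L}t^{-1/n}$, where $L$ depends only on $m$ and $n$. For
instance, $\e$ is of this kind. Only finitely many such quantities
occur, so a single $L$ serves for all of them. We fix $\tau$ with
$\tau(L+p^2)<1/n$. For large $t$, each of them then satisfies
\begin{equation}\label{rho}
\rho\le\delta^{p^2}.
\end{equation}

We shall apply Lemma \ref{chain} to $(1-y)^{1-p}-1$ and $\log(1-y)$ with
$y=U$. These functions of $y$ vanish at $0$. They can be modified
outside a neighbourhood of $[-1,1-\delta]$ so as to become smooth and
compactly supported, with $C^m$-norms bounded by $C$ times a fixed power
of $1/\delta$. Consequently, the errors in the chain and product rules
below have $L^p(B_t)$-norms at most $\rho\e$. Their integrals against
$F_U$ are at most $\rho\e^p$, and so are all integrals containing $g_U$.

\emph{Step 1: the logarithmic estimate.} We test \eqref{weak} for $U$
with $\varphi=\eta_t^n(v^{1-p}-1)$, which lies in $W_0^{m,p}(\Omega)$ by
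Lemma \ref{chain}(iii). We have
$$
D\varphi=(p-1)\eta_t^nv^{-p}DU+n\eta_t^{n-1}(v^{1-p}-1)D\eta_t+R,
\qquad\|R\|_p\le\rho\e .
$$
Since $|v^{1-p}-1|\le Cv^{1-p}$, this gives
$$
\int\eta_t^n\frac{|DU|^p}{v^p}\le
C\int\eta_t^{n-1}\frac{|DU|^{p-1}}{v^{p-1}}|D\eta_t|+\rho\e^p .
$$
Now $(n-1)p'\ge n$ because $p\le n$. Young's inequality and \eqref{eta}
therefore yield
\begin{equation}\label{log}
\|DU/v\|_{L^p(B_{2t})}\le C\e .
\end{equation}

\emph{Step 2: the moments of $v$.} Put $\ell=\log v$. Then
$$
\|D\ell+DU/v\|_{L^p(B_t)}\le\rho\e,\qquad
t^{-1/n}[\ell]_{B_t}\le\rho\e .
$$
Hence $[\ell]_{B_{4t}}\le C\e$ by \eqref{log} and Lemma \ref{means}(iv).
Let
$$
v_0=\exp\mean\ell_{4t}\in[\delta,2].
$$
For $4t\le s\le16t$, Lemma \ref{means}(ii) gives
$\mean\ell_s\le\log v_0+C$. By Lemma \ref{means}(i), the part of $S_s$
on which $\ell>\mean\ell_s+1$ has relative measure at most $C\e^p$.
Using $v\le2$ and \eqref{rho}, we obtain
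$$
\fint_{S_s}v^k\le Cv_0^k+\rho\le Cv_0^k,\qquad 0<k\le p^2 .
$$
At most $13t$ of these shells cover $B_{4t}\setminus B_{16t}$ up to a
null set. So \eqref{eta} implies
\begin{equation}\label{moment}
\int v^k|D\eta_s|^p\le Cv_0^k\e^p\qquad
\text{for }s\in\{4t,8t\},\ 0<k\le p^2 .
\end{equation}

\emph{Step 3: the energy.} We test \eqref{weak} for $U$ with
$\eta_{4t}U$. By \eqref{log}, \eqref{moment} and \eqref{rho},
\begin{align*}
\int_{B_{8t}}|DU|^p&\le C\int|DU|^{p-1}|D\eta_{4t}|+\rho\e^p\\
&\le C\|DU/v\|_{L^p(B_{2t})}^{p-1}\|v^{p-1}D\eta_{4t}\|_p+\rho\e^p
\le Cv_0^{p-1}\e^p .
\end{align*}

\emph{Step 4: the capacity.} Step 3, \eqref{moment} and the product rule
give
$$
\|D(\eta_{8t}v)\|_p^p\le C(v_0^{p-1}+v_0^p+\rho^p)\e^p
\le Cv_0^{p-1}t^{1-p}.
$$
Choose $U_k\in C_c^\infty(\Omega)$ with $U_k\to U$ in $W^{m,p}$. The
functions $\eta_{8t}(1-U_k)$ are supported in the unit ball, equal $1$
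near $\bar B_{32t}\setminus\Omega$, and converge to $\eta_{8t}v$. By
\eqref{cap} and \eqref{CZ}, we conclude that
$\omega(32t)^{p-1}\le Cv_0^{p-1}t^{1-p}$. Together with Jensen's
inequality this gives
$$
c\,\theta(32t)\le v_0\le\mean v_{4t}=1-|\mean u_{4t}|/H .
$$
Thus $|\mean u_{4t}|\le(1-c\,\theta(32t))M(t)+\delta$. Finally,
Proposition \ref{DG} with $2B=B_{4t}$ and Lemma \ref{energy} show that
$M(32t)\le|\mean u_{4t}|+C_u\e$. This proves \eqref{one-step}.
\end{proof}

\subsection{Proof of Theorem \ref{decay}}

Since $\theta\le C$, we can decrease $c$ in \eqref{one-step} so that
$e^{c\theta(t)}\le32^{\tau/2}$ for $t\ge3$. Fix a large $t_0$, and put
$$
t_j=32^jt_0,\qquad\Pi_j=\exp\Big(c\sum_{i=1}^j\theta(t_i)\Big)
\le32^{\tau j/2}.
$$
Then \eqref{one-step} gives
$$
\Pi_{j+1}M(t_{j+1})\le\Pi_jM(t_j)+C_u32^{-\tau j/2}.
$$
Hence $M(t_j)\le C_u/\Pi_j$. As $\omega$ is non-increasing, we have
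$\int_{t_i}^{t_{i+1}}\omega\le31\,\theta(t_i)$. For
$t_j\le t\le t_{j+1}$ it follows that
$$
M(t)\le M(t_j)\le
C_u\exp\Big(-\frac c{31}\int_{t_1}^{t_{j+1}}\omega\Big)
\le C_u\exp\Big(-\frac c{31}\int_0^t\omega\Big).
$$
For $t\le t_0$ the assertion follows from the boundedness of $u$. This
proves Theorem \ref{decay}.

Applying it to $u-\psi$, we obtain Theorem \ref{main-E}, and with it the
sufficiency of \eqref{wiener}. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The irregular points}\label{nec}

We now turn to the necessity of \eqref{wiener}. Put
$$
\beta=\frac1{n(p+1)},\qquad\vartheta(t)=\theta(t)+t^{-\beta}.
$$
By the definition of $\theta$, for each $t\ge1$ there is a function
$z_t\in C_c^\infty(\R^n)$ such that
\begin{equation}\label{z}
z_t=1\text{ near }\bar B_t\setminus\Omega,\qquad
\|z_t\|_{W^{m,p}}\le\vartheta(t)^{1/p'}\e_t .
\end{equation}
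The trace inequality on $\partial B_0$ and Lemma \ref{means}(i),(ii)
show that
\begin{equation}\label{z-mean}
|\mean{z_t}_s|+\Big(\fint_{S_s}|z_t|^p\Big)^{1/p}
\le C\vartheta(t)^{1/p'},\qquad0\le s\le2t .
\end{equation}

\subsection{The variation of the spherical means}

An energy estimate alone bounds the variation of the means of a solution
by $C\vartheta^{1/p'}$, which need not be summable. The point of the
next result is the exponent $1$.

\begin{prop}\label{drop} There is a constant $\vartheta_0\in(0,1)$,
depending only on $n,D,\lambda,\Lambda$, with the following property.
Let $t\ge2$ and $\vartheta(t)\le\vartheta_0$. Let $w$ be a
quasi-solution whose defect vanishes on $B_t$, and assume that
$$
[w]_{B_t}\le\e_t,\qquad|\mean w_t|\le2 .
$$
Then
$$
[w]_{B_{4t}}\le\e_{4t},\qquad
|\mean w_{16t}-\mean w_{4t}|\le C\vartheta(t).
$$
\end{prop}

\begin{proof} Write $\e=\e_t$, $\vartheta=\vartheta(t)$ and $z=z_t$. The
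choice of $\beta$ ensures that
\begin{equation}\label{order}
\e\le t^{-1/n}\le\vartheta^{p+1}.
\end{equation}
By Lemma \ref{means}(iii), there is $s\in[t,2t-1]$ with
$[w]_{S_s}\le Ct^{-1/n}\e$. Put $a=\mean w_s$. Lemma \ref{means}(ii)
gives $|a|\le C$.

If $\vartheta_0$ is small, then $|\mean z_s|\le1/2$ by \eqref{z-mean}.
We define
$$
\tilde z=\zeta_s\,\frac{z-\mean z_s}{1-\mean z_s}.
$$
Then $\|D\tilde z\|_p\le C\vartheta^{1/p'}\e$ by \eqref{zeta}, Lemma
\ref{means}(i) and \eqref{z}. Moreover, $\zeta_s-\tilde z$ is a multiple
of $\zeta_s(1-z)$, so it belongs to $C_c^\infty(\Omega)$. For every
$\phi$ as in Lemma \ref{chain}(ii), we therefore have
$$
\zeta_s\phi(w)-\phi(0)\tilde z
=\zeta_s\big(\phi(w)-\phi(0)\big)+\phi(0)(\zeta_s-\tilde z)
\in W_0^{m,p}(\Omega).
$$
Let $X=\|Dw\|_{L^p(B_s)}$. Testing \eqref{weak} with this function gives
\begin{equation}\label{key}
\Big|\int F\cdot D(\zeta_s\phi(w))\Big|
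\le C|\phi(0)|\,X^{p-1}\vartheta^{1/p'}\e .
\end{equation}

We first take $\phi(y)=y-a$. By \eqref{zeta} and Lemma \ref{means}(i),
$$
\|D(\zeta_s(w-a))-\zeta_sDw\|_p\le Ct^{-1/n}\e .
$$
Since $\zeta_s=1$ on $B_{s+1}$, \eqref{quasi} and \eqref{key} imply
$$
X^p\le CX^{p-1}(\vartheta^{1/p'}+t^{-1/n})\e+C(t^{-1/n}\e)^p .
$$
By \eqref{order}, it follows that
\begin{equation}\label{X}
X\le C\vartheta^{1/p'}\e .
\end{equation}
Lemma \ref{means}(iv) now gives $[w]_{B_{4t}}\le C\vartheta^{1/p'}\e$.
For small $\vartheta_0$ this is the first assertion.

Next, let $s'\in\{4t,16t\}$ and $d=|\mean w_{s'}-a|$. Then $d\le C$ by
Lemma \ref{means}(ii). It suffices to prove $d\le C\vartheta$, so we may
assume that $d>\vartheta$. Fix a smooth $\phi_0$ with $\phi_0(y)=y$ on
$[-1,1]$, such that $0\le\phi_0'\le1$ and $\phi_0'$ has compact support.
We put
$$
\phi(y)=d\,\phi_0\Big(\frac{y-a}d\Big),\qquad V=\zeta_s\phi(w).
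$$
Then $|\phi(y)|\le\min(Cd,|y-a|)$ and $|\phi^{(l)}|\le Cd^{1-l}$. As
$\e\le d$, Lemma \ref{chain}(ii), \eqref{zeta} and \eqref{order} give
$$
DV=\zeta_s\phi'(w)Dw+R,\qquad
\|R\|_p\le C\e^2/d+Ct^{-1/n}\e\le C\vartheta^p\e .
$$
We insert this and \eqref{X} in \eqref{key}. Since $p/p'=p-1$, we obtain
$$
\int\zeta_s\phi'(w)|Dw|^p\le Cd\,\vartheta^{p-1}\e^p+C\vartheta^p\e^p
\le Cd\,\vartheta^{p-1}\e^p .
$$
Because $0\le\zeta_s\phi'(w)\le1$, the same bound holds for
$\|DV\|_p^p$. Now $\mean V_s=0$, so \eqref{CZ} and Lemma \ref{means}(ii)
yield
$$
|\mean V_{s'}|\le Ct^{1/p'}\|DV\|_p\le Cd^{1/p}\vartheta^{1/p'}.
$$
On the other hand, $V=\phi(w)$ near $\partial B_{s'}$, the function
$\phi$ is $1$-Lipschitz, and $|\phi(\mean w_{s'})|=d$. Lemma
\ref{means}(i) therefore gives $|\mean V_{s'}|\ge d-C\e$. Thus
$$
d\le C\vartheta+Cd^{1/p}\vartheta^{1/p'},
$$
which implies $d\le C\vartheta$.
\end{proof}

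\subsection{Proof of Theorem \ref{main-W}}\label{proof-W}

Assume that $\int_0^\infty\omega\,dt<\infty$. It remains to show that
$0$ is not regular. For $T\ge1$ put $t_j=3T\cdot4^j$, $j\ge0$. Since
$\theta(t)\le2\int_{t/2}^t\omega$, we have
\begin{equation}\label{tail}
\vartheta(T)+\sum_{j\ge0}\vartheta(t_j)\to0\qquad\text{as }T\to\infty .
\end{equation}

Let $\psi=\eta_T$, and let $u$ be any solution of \eqref{DP}, extended
by $\psi$ outside $\Omega$. By \eqref{z} we have
$\psi(1-z_T)\in C_c^\infty(\Omega)$. So $u-\psi z_T$ is an admissible
test function, and \eqref{struct} gives
$\|Du\|_p\le C\|D(\psi z_T)\|_p$. Summing over shells and using
\eqref{eta} and \eqref{z-mean}, we find
$\|z_TD\psi\|_p\le C\vartheta(T)^{1/p'}\e_T$. Hence Lemma
\ref{chain}(i), \eqref{z} and \eqref{CZ} show that
$$
[u]\le C\vartheta(T)^{1/p'}\e_T .
$$
For large $T$, the function $u$ is supported in $B_{-T}$. Lemma
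\ref{means}(ii) then gives $|\mean u_s|\le C\vartheta(T)^{1/p'}$ for
$s\le12T$.

The function $w=\psi-u$ is a quasi-solution. On $B_{2T}$ its defect
vanishes and $w=1-u$. Put $a_j=\mean w_{t_j}$. For large $T$, the last
two estimates imply
\begin{equation}\label{start}
[w]_{B_{t_0}}<\e_{t_0},\qquad|a_0-1|<\tfrac14,\qquad|a_1-1|<\tfrac14 .
\end{equation}
By \eqref{tail}, we may also assume that $\vartheta(t_j)\le\vartheta_0$
for all $j$ and that $C\sum_j\vartheta(t_j)\le1/4$, where $C$ is the
constant of Proposition \ref{drop}.

We claim that, for all $j$,
\begin{equation}\label{claim}
[w]_{B_{t_j}}\le\e_{t_j}\quad\text{and}\quad|a_j-1|\le\tfrac12 .
\end{equation}
For $j=0$ this is contained in \eqref{start}. If it holds for the
indices $0,\dots,j$, then Proposition \ref{drop} applies at
$t_0,\dots,t_j$. It gives $[w]_{B_{t_{j+1}}}\le\e_{t_{j+1}}$ and
$|a_{i+2}-a_{i+1}|\le C\vartheta(t_i)$ for $i\le j$. Hence
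$|a_{j+1}-a_1|\le1/4$, and \eqref{claim} holds for $j+1$.

If $0$ were regular, then $\esssup_{B_t}|w|$ would tend to $0$, because
$w=0$ outside $\Omega$. This contradicts $a_j\ge1/2$. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Some special cases}\label{cases}

For $p=2$ we obtain a higher-order version of the theorem of Littman,
Stampacchia and Weinberger.

\begin{ex}\label{ex-lin} Let $n=2m$ and
$$
\mathcal L=(-1)^m\sum_{|\alpha|=|\gamma|=m}
\partial^\alpha\,a_{\alpha\gamma}(x)\,\partial^\gamma ,
$$
where the matrix $(a_{\alpha\gamma})$ is real, bounded and measurable,
and its symmetric part is uniformly positive definite. Then $\mathcal L$
and $(-\Delta)^m$ have the same regular boundary points.
\end{ex}

The choice $D=\Delta$ gives nonlinear examples of fourth order.

\begin{ex} Let $n\ge3$, and let $a$ be a measurable function between two
positive constants. A point $x_0\in\partial\Omega$ is regular for
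$\Delta(a|\Delta u|^{n/2-2}\Delta u)=0$ if and only if
$$
\int_0^1\capa_{2,n/2}\big(\bar B(x_0,r)\setminus\Omega\big)^{\frac2{n-2}}
\,\frac{dr}r=\infty .
$$
\end{ex}

The capacity \eqref{cap} is comparable to the Bessel capacity $C_{m,p}$
\cite[Section 3.3]{AH}. So the failure of \eqref{wiener} means that
$\R^n\setminus\Omega$ is $(m,p)$-thin at $x_0$. Hedberg and Wolff
\cite{HW} proved that the points of a set at which that set is thin form
a set of $C_{m,p}$-capacity zero (see also \cite[Section 6.3]{AH}). Thus
Theorem \ref{main-W} has the following consequence.

\begin{corr}[Kellogg property] For every bounded open set $\Omega$, the
set of boundary points which are irregular for \eqref{DP} has
$C_{m,p}$-capacity zero.
\end{corr}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Further results and remarks}\label{further}

\subsection{Complex coefficients}

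Here we prove Theorem \ref{main-C}. Let $n=2$, $m=1$ and $\alpha=1+6i$.
All coefficients below have real part $1$, so the Lax--Milgram lemma
applies. Fix $\psi\in C_c^\infty(\R^2)$ which vanishes on $B(0,1/2)$ and
equals $1$ near the unit circle.

We construct domains $\Omega_j\ni0$ and coefficients $a_j$ such that
$a_j=\alpha$ on a disc $O_j\subset\Omega_j$ centred at $0$. Let $u_j$ be
the corresponding solution with data $\psi$, extended by $\psi$. It is
harmonic in $O_j$, and we put $c_j=u_j(0)$. We start with
$\Omega_0=O_0=B_0$ and $a_0=\alpha$, so that $c_0=1$.

Suppose that stage $j$ is given. For large $T$ let $r=e^{-T}$,
$y=(2r,0)$ and $B=B(y,r)$. We set
$$
\Omega_{j+1}=\Omega_j\setminus\bar B(y,r^2),\qquad O_{j+1}=B_T,
$$
and we define $a_{j+1}=\bar\alpha$ on $B$ and $a_{j+1}=a_j$ elsewhere.

\begin{lemm}\label{amplify} As $T\to\infty$, we have
$\|\nabla(u_{j+1}-u_j)\|_2\to0$ and $c_{j+1}\to\alpha c_j/2$.
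\end{lemm}

\begin{proof} Constants may depend on stage $j$, but not on $T$. Cut off
the function $-\log|x-y|$ by a fixed function which is supported in
$O_j$ and equals $1$ near $0$. Correct it by an element of
$W_0^{1,2}(\Omega_j)$ to a solution $G$ of
$\operatorname{div}(a_j\nabla G)=0$ in $\Omega_j\setminus\{y\}$. The
correction is bounded in $W^{1,2}$. Hence $G=-\log|x-y|+h$ on a fixed
disc around $0$, where $h$ is harmonic and bounded uniformly in $T$.

Define $\mu$ and $\nu$ by
$$
\alpha\mu=\bar\alpha\nu,\qquad u_j(y)-\mu h(y)=(\mu+\nu)T,
$$
and put $f=u_j-\mu h$. Since $\alpha+\bar\alpha=2$, we have
$\mu T\to\bar\alpha c_j/2$ and $\nu T\to\alpha c_j/2$. Let $\xi$ be
smooth with $0\le\xi\le1$, $\xi=0$ on $B(y,r/2)$, $\xi=1$ near
$\partial B$ and $|\nabla\xi|\le C/r$. We define
$$
v=\begin{cases}
u_j-\mu G&\text{outside }B,\\
\nu\log(|x-y|/r^2)+\xi\,(f-f(y))&\text{for }r^2<|x-y|<r,\\
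0&\text{for }|x-y|\le r^2 .
\end{cases}
$$
The first two expressions both equal $\nu T+f-f(y)$ on $\partial B$. So
$v-\psi\in W_0^{1,2}(\Omega_{j+1})$. Moreover,
$\|\nabla(v-u_j)\|_2\le CT^{-1/2}$.

Let $\varphi\in W_0^{1,2}(\Omega_{j+1})$. We integrate by parts on both
sides of $\partial B$ and use that $f$ is harmonic in $B$. This gives
$$
\int a_{j+1}\nabla v\cdot\nabla\varphi
=\frac{\bar\alpha\nu-\alpha\mu}r\int_{\partial B}\varphi
+\int_B\big(\bar\alpha\nabla(\xi(f-f(y)))-\alpha\nabla f\big)
\cdot\nabla\varphi .
$$
The first term vanishes, and the second is at most
$Cr\|\nabla\varphi\|_2$ in absolute value. Hence
$\|\nabla(u_{j+1}-v)\|_2\le Cr$, which proves the first assertion.

The function $u_{j+1}-v$ is harmonic in $B_T$. The mean value property
and Lemma \ref{means}(ii) therefore give
$|c_{j+1}-v(0)|\le CT^{1/2}r$. Finally,
$v(0)=f(0)+\mu\log(2r)=\nu T+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-C}] At stage $j$ we first fix
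$t_j\ge t_{j-1}+1$ (with $t_{-1}=0$) such that $\bar B_{t_j}\subset O_j$
and $\|\nabla(\eta_{t_j}u_j)\|_2\le2^{-j}$. Since $|\alpha|/2>3$, Lemma
\ref{amplify} then allows us to choose $T=T_j$ such that
$$
\bar B\subset B_{2t_j},\qquad|c_{j+1}|\ge3|c_j|,\qquad
\|\nabla(u_{j+1}-u_j)\|_2\le2^{-j}/t_j .
$$
Let $\Omega=\bigcap_j\Omega_j\setminus\{0\}$, $a=\lim a_j$, and let $u$
be the limit of the $u_j$ in $W^{1,2}$. The set $\Omega$ is a punctured
disc from which disjoint closed discs converging to $0$ have been
removed, so it is a domain.

The functions $(1-\eta_{t_j})(u_j-\psi)$ lie in $W_0^{1,2}(\Omega)$ and
converge to $u-\psi$. On each compact subset of $\Omega$ we have $a_j=a$
for large $j$. Thus $u$ solves the Dirichlet problem. Since
$\mean{u_j}_{t_j}=c_j$, Lemma \ref{means}(ii) gives
$$
|\mean u_{t_j}|\ge|c_j|-Ct_j^{1/2}\sum_{i\ge j}2^{-i}/t_i\ge3^j-C ,
$$
with an absolute constant $C$. Hence $u$ is unbounded near $0$.

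For $t\le T_j-2$, the set $\bar B_t\setminus\Omega$ contains a disc of
radius $e^{-2T_j}$. By Lemma \ref{means}(ii), applied at its centre,
this disc has capacity at least $c/T_j$. Therefore
$\int_{T_j/2}^{T_j-2}\omega\ge c$ for all large $j$, and \eqref{wiener}
holds.
\end{proof}

\subsection{Right-hand sides and lower-order terms}\label{lower}

Let $B\supset\bar\Omega$ be a ball and $1<s<p$. Suppose that
$u\in W_0^{m,p}(\Omega)$ satisfies
$$
\int A(x,Du)\cdot D\varphi=\Phi(\varphi),\qquad
\varphi\in W_0^{m,p}(\Omega),
$$
where $\Phi$ is a bounded linear functional on $W_0^{m,s}(B)$. By the
Calder\'on--Zygmund inequality in $L^s$ and the Hahn--Banach theorem,
$\Phi(\varphi)=\int G\cdot D\varphi$ for some $G\in L^{s'}(B)$. Then $u$
is a quasi-solution with $F=A(x,Du)-G$, $g=C|G|^{1/(p-1)}$ and
$q=s'(p-1)>p$. So Theorem \ref{decay} applies to $u$.

Taking $s$ close to $p$, we see that this covers right-hand sides in
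$L^r$ for any $r>1$. For $p=2$ it also covers terms
$\int b\,\partial^\gamma u\,\partial^\alpha\varphi$ with
$b\in L^\infty$, $|\alpha|,|\gamma|\le m$ and $|\alpha|+|\gamma|<2m$.
Indeed, Sobolev's embedding gives $\partial^\alpha\varphi\in L^2$ if
$|\alpha|<m$, and $\partial^\gamma u\in L^{s'}$ if $|\gamma|<m$.

In particular, in local coordinates the boundary estimate holds for the
Paneitz operator in dimension four and for the critical GJMS operator
$P_n$ \cite{GJMS} of any smooth Riemannian metric in even dimension $n$.

\subsection{Maz'ya's definition of regularity}

In \cite{M02}, a point is called regular if the solution of
$\mathcal Lw=f$, $w\in W_0^{m,2}(\Omega)$, tends to $0$ at that point
for every $f\in C_c^\infty(\Omega)$. For the operators of Example
\ref{ex-lin}, this property is also equivalent to \eqref{wiener}.
Sufficiency was shown in Section \ref{lower}.

For necessity, let $w=\psi-u$ be the function of Section \ref{proof-W}.
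Then $\mathcal Lw=\mathcal L\psi$ in $W^{-m,2}(\Omega)$. The space
$C_c^\infty(\Omega)$ is dense in $W^{-m,2}(\Omega)$, and multiplication
by $1-\zeta_{2T}$ is continuous on the latter and fixes
$\mathcal L\psi$. Hence there are $f_k\in C_c^\infty(\Omega)$, vanishing
on $B_{3T}$, whose solutions $w_k$ converge to $w$ in $W^{m,2}$.

For large $k$, the function $w_k$ satisfies the strict inequalities
\eqref{start}. The proof of Proposition \ref{drop} uses only test
functions supported in $B_t$. So \eqref{claim} holds for $w_k$, and
$w_k$ does not tend to $0$ at the origin.

\subsection{Remaining questions}

Theorem \ref{main-W} concerns the boundary values of $u$ and says
nothing about those of its derivatives. In the presence of lower-order
terms we have proved only the sufficiency of \eqref{wiener}. Finally,
since $\theta$ is bounded, the right-hand side of \eqref{modulus} decays
at best like a negative power of $\log(1/|x-x_0|)$. It would be
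interesting to have a single estimate which implies the Wiener test and
also gives H\"older continuity for uniformly thick complements.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
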